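\documentclass[11pt,twoside]{article}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}{Question}

\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\R{{\mathbb R}}
\def\Br{\mathrm{Br}}\def\cO{{\mathcal O}}\def\m{{\mathfrak m}}
\def\be{\beta}\def\ga{\gamma}\def\sig{\sigma}\def\La{\Lambda}
\def\wtil{\widetilde}
\def\Proof{\paragraph{Proof.}}
\def\Remark{\paragraph{Remark.}}
\def\done{\hfill$\square$\par\medskip}

\begin{document}

\title{\bf The braid group on $n$ strands has\\ CAT(0) dimension $n-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the braid group on $n$ strands acts freely, by semi-simple
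isometries and with quasi-isometrically embedded orbits, on the product of a
line and a Euclidean building of type $\wtil A_{n-2}$. Its CAT(0) dimension is
therefore equal to its geometric dimension, $n-1$. This was known for
$n\leq 7$. The two dimensions also agree for the Artin groups of types $B_n$,
$\wtil A_n$ and $\wtil C_n$. The action is not cocompact, but the dual braid
complex appears in our space as a full subcomplex.
\end{abstract}

The \emph{geometric dimension} of a group $G$ is the least dimension of a
$K(G,1)$ complex. Its \emph{CAT(0) dimension} is the least covering dimension
of a complete CAT(0) space on which $G$ acts properly discontinuously by
semi-simple isometries. N.~Brady and J.~Crisp \cite{BC} and M.~Bridson
\cite{Br2} discovered that these two numbers can be finite and different. The
examples of \cite{BC} are Artin groups on three generators, so a gap already
occurs among very small Artin groups. It has recently been shown that there is
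even an Artin group with no geometric action on a proper CAT(0) space
\cite{OAI}.

For the most familiar Artin groups, the braid groups $\Br_n$, the CAT(0)
dimension has been known in only a few cases. The geometric dimension of
$\Br_n$ is $n-1$, and is attained by the \emph{dual braid complex} of T.~Brady
\cite{Bra}. T.~Brady and J.~McCammond \cite{BMcC} gave this complex a piecewise
Euclidean metric and conjectured that it is CAT(0). The conjecture is proved
for $n\leq 5$ in \cite{BMcC}, for $n=6$ in \cite{HKS} and for $n=7$ in
\cite{Je}. For general $n$, D.~Krammer's formula for the Garside length
\cite{Kr} yields a proper action on a building of dimension $n(n-1)/2$.

In this paper we find the CAT(0) dimension of every braid group.

\begin{thmA}
Let $n\geq 3$. The group $\Br_n$ acts freely by semi-simple isometries on a
complete piecewise Euclidean CAT(0) complex $X_n$ of dimension $n-1$, and the
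orbit maps are quasi-isometric embeddings. The space $X_n$ is the product of
$\R$ and a Euclidean building of type $\wtil A_{n-2}$. In particular, $\Br_n$
has CAT(0) dimension $n-1$.
\end{thmA}

It follows that there is no dimension gap for the Artin groups of types $B_n$,
$\wtil A_n$ and $\wtil C_n$ either. It also follows that the mapping class
group of genus two, for which Bridson \cite{Br3} found a proper semi-simple
action in dimension $18$, has a subgroup of index $6$ with CAT(0) dimension
$3$. See Corollary~\ref{others}.

The vertices of $X_n$ are lattices in a vector space of dimension $n-1$.
Theorem~A rests on an exact description of the braids which carry one
particular lattice into itself.

\begin{thmB}
There is a vertex $\La$ of $X_n$ such that $\be\La\subseteq\La$ if and only if
the braid $\be$ lies in the Birman--Ko--Lee monoid. The map
$\be\mapsto\be\La$ identifies the dual braid complex with a full subcomplex of
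$X_n$, isometrically on each simplex.
\end{thmB}

Two limitations should be stated at once. The action on $X_n$ is not
cocompact, and we do not prove that $\Br_n$ is a CAT(0) group or settle the
conjecture of \cite{BMcC}. Also, $X_n$ has finitely many shapes but is not
locally finite, so its metric topology is not the CW topology. This is why we
measure dimension by covering dimension, as in \cite{Br2}. The lower bound of
\cite{BC} is proved in that setting too.

The idea is to repair the reduced Burau representation. It has the right
degree, $n-1$, but it is not faithful for $n\geq 5$ \cite{Big}, because terms
in its matrix entries can cancel. We keep the free group elements from which
those terms come, so that nothing cancels, and we allow braids to act on the
scalars. The result is the classical Magnus representation
\cite[Chapter~3]{Bi}, read as a semilinear action over a valued division ring.
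Such an action still induces isometries of a building.

Several ingredients have earlier sources. The use of degrees over division
rings is familiar from higher-order Alexander invariants; see \cite{Ha,FK}.
S.~Witzel and M.~Zaremsky \cite{WZ} studied the Burau representation of
$\Br_4$ by means of a building. The links of the dual braid complex were
embedded in spherical buildings in \cite{BMcC}. The closest work is that of
T.~Ito and B.~Wiest \cite{IW}, who showed that the dual Garside length of a
braid is detected by the way its curve diagram crosses a system of walls, and
applied this to the Lawrence--Krammer representation (see \cite{LQ} for a
categorical analogue). Proposition~\ref{key} is a version of their
wall-crossing principle, for which we give a direct proof.

Section~\ref{Sect1} collects the facts about buildings that we need, and
Section~\ref{Sect2} constructs the action. Theorem~B is proved in
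Section~\ref{Sect3}, and Theorem~A and its consequences in
Section~\ref{Sect4}. In Section~\ref{Sect5} we explain why the method does not
give a cocompact action, and pose some questions.

\section{Lattices and Euclidean buildings}\label{Sect1}

In this section we describe the building of a vector space over a valued
division ring, and the isometries induced by semilinear maps. The material is
standard. For CAT(0) spaces we follow \cite{BH}. Recall that an isometry is
\emph{semi-simple} if its displacement function attains its infimum.

Let $D$ be a division ring which is complete with respect to a discrete
valuation $v:D\to\Z\cup\{\infty\}$, and choose $t$ with $v(t)=1$. Put
\[
\cO=\{c\in D \mid v(c)\geq 0\},\qquad \m=\{c\in D\mid v(c)>0\}=t\cO=\cO t .
\]
Let $V$ be a left vector space over $D$ of dimension $d\geq 2$. A
\emph{lattice} is the left $\cO$-span of a basis of $V$. If $L$ is a lattice,
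then so is $t^kL$ for each $k\in\Z$. For lattices $L'\subseteq L$ we write
$[L:L']$ for the length of the $\cO$-module $L/L'$. Given any two lattices $L$
and $L'$, there are an $\cO$-basis $b_1,\dots,b_d$ of $L$ and integers
$m_1,\dots,m_d$ such that the vectors $t^{m_i}b_i$ form an $\cO$-basis of $L'$.
We call the $m_i$ the \emph{exponents} of $L'$ relative to $L$.

Let $X(V)$ be the simplicial complex whose vertices are the lattices and whose
simplices are the chains
\[
L_0\supsetneq L_1\supsetneq\dots\supsetneq L_k\supseteq tL_0 .
\]
Each simplex is made Euclidean by giving the edge from $L_i$ to $L_j$, for
$i<j$, the length $\sqrt{[L_i:L_j]}$. For a fixed basis $b_1,\dots,b_d$, the
lattices $\bigoplus\cO t^{y_i}b_i$, with $y\in\Z^d$, span a copy of $\R^d$
triangulated by the hyperplanes $y_i\in\Z$ and $y_i-y_j\in\Z$.

Let $Y(V)$ be the complex whose vertices are the classes
$[L]=\{t^kL\mid k\in\Z\}$ and whose simplices are the images of those of
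$X(V)$. It is metrized so that each of the above copies of $\R^d$ maps onto its
orthogonal quotient by the diagonal line.

\begin{prop}\label{building}
\begin{enumerate}
\item The complex $Y(V)$ is a Euclidean building of type $\wtil A_{d-1}$, and
$X(V)$ is isometric to $\R\times Y(V)$. Both are complete CAT(0) complexes with
finitely many shapes. Their dimensions, simplicial or covering, are $d-1$ and
$d$ respectively.
\item If $L'$ has exponents $m_1,\dots,m_d$ relative to $L$, with mean
$\overline m$, then
\[
d_X(L,L')^2=\sum_i m_i^2,\qquad
d_Y([L],[L'])^2=\sum_i (m_i-\overline m)^2 .
\]
\end{enumerate}
\end{prop}

The space $X(V)$ is the extended Bruhat--Tits building of $GL(V)$. See
\cite{BT} and \cite[Chapter~9]{Ro} for the construction,
\cite[II.10A]{BH} for the CAT(0) property, and \cite{LS} for the dimension.
Part (2) says that apartments are isometrically embedded.

An additive bijection $g:V\to V$ will be called \emph{semilinear} if there is
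an automorphism $\theta$ of $D$, preserving $v$, such that
$g(cu)=\theta(c)g(u)$ for all $c\in D$ and $u\in V$.

\begin{lemma}\label{semilinear}
A semilinear map $g$ permutes the lattices, and
\[
g(tL)=t\,gL,\qquad [gL:gL']=[L:L']\quad\text{for } L'\subseteq L .
\]
It induces semi-simple simplicial isometries of $X(V)$ and $Y(V)$.
\end{lemma}

\Proof
The map $g$ carries bases to bases. Since $\theta(\cO)=\cO$, it permutes the
$\cO$-submodules of $V$ and preserves inclusions, hence lengths. Since
$tL=\m L$ and $\theta(\m)=\m$, it commutes with $L\mapsto tL$. So $g$ induces
simplicial isometries of both complexes. By \cite{Br1}, every cellular isometry
of a connected piecewise Euclidean complex with finitely many shapes is
semi-simple.
\done

\section{A semilinear action of the braid group}\label{Sect2}

In this section we construct the vector space on which $\Br_n$ acts, and a
formula for the action in which no cancellation occurs.

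Fix $n\geq 3$. Let $F$ be the free group on $x_1,\dots,x_n$ and put
$z=x_1x_2\cdots x_n$. By Artin's theorem \cite[Chapter~1]{Bi}, we may identify
$\Br_n$ with the group of those automorphisms of $F$ which fix $z$ and send
each generator to a conjugate of a generator. They are the automorphisms
induced by homeomorphisms of an $n$-punctured disc that fix its boundary. We
compose them as functions. The standard generator $\sig_i$ is given by
\[
\sig_i(x_i)=x_ix_{i+1}x_i^{-1},\qquad \sig_i(x_{i+1})=x_i,\qquad
\sig_i(x_k)=x_k\ \text{ otherwise.}
\]
Let $\delta=\sig_1\sig_2\cdots\sig_{n-1}$. Then
$\delta(x_i)=x_1x_{i+1}x_1^{-1}$, with indices taken modulo $n$. It follows
that $\delta^n$ is the conjugation $g\mapsto zgz^{-1}$. This element generates
the centre of $\Br_n$.

Let $\phi:F\to\Z$ be the homomorphism with $\phi(x_i)=1$ for all $i$. It is
preserved by every braid.

\begin{lemma}\label{ring}
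There is a complete discretely valued division ring $D$, containing the group
algebra $\Q[F]$, with the following properties.
\begin{enumerate}
\item For an element $\sum\lambda_g\,g$ of $\Q[F]$, we have
$v(\sum\lambda_g\,g)=\min\{\phi(g)\mid\lambda_g\neq 0\}$.
\item The action of $\Br_n$ on $F$ extends to an action on $D$ by automorphisms
preserving $v$. The element $\delta^n$ acts as conjugation by $z$.
\end{enumerate}
\end{lemma}

\Proof
Let $N=\ker\phi$, a free group. We use the following theorem of Cohn
\cite[Chapter~7]{Co}. The group algebra of a free group is a free ideal ring,
and so has a universal field of fractions. This is a division ring
$K\supseteq\Q[N]$, generated by $\Q[N]$, to which every automorphism of $\Q[N]$
extends uniquely.

Put $t=x_1$, and let $\tau$ be the automorphism of $K$ which extends
$g\mapsto tgt^{-1}$. Let $D$ be the division ring of twisted Laurent series
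\[
\sum_{j\geq j_0}c_jt^j,\qquad c_j\in K,\qquad\text{where}\quad tc=\tau(c)t ,
\]
and let $v$ be the order of a series. Then $D$ contains
$\Q[F]=\bigoplus_j\Q[N]t^j$, and (1) holds.

A braid $\be$ preserves $N$, and so acts on $K$. Write $\be(t)=ut$ with
$u\in N$. The identity $\be(\tau(c))=u\,\tau(\be(c))\,u^{-1}$ holds for
$c\in N$, and hence for all $c\in K$ by uniqueness of extensions. Therefore
\[
\be\Big(\sum c_jt^j\Big)=\sum\be(c_j)(ut)^j
\]
defines an automorphism of $D$. It preserves $v$, because $(ut)^j\in Nt^j$. An
automorphism of $D$ which preserves $v$ is continuous, and so is determined by
its effect on $F$. This shows both that we have defined an action and that
$\delta^n$ acts as stated.
\done

From now on $D$ is this division ring and $t=x_1$. Let $e_1,\dots,e_n$ be the
standard basis of the left vector space $D^n$, and define
\[
A=\Big\{\sum c_ie_i\ \Big|\ \sum c_i=1\Big\},\qquad
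V=\Big\{\sum c_ie_i\ \Big|\ \sum c_i=0\Big\},\qquad
\La=V\cap\cO^n .
\]
Thus $A$ is an affine space over $V$, the dimension of $V$ is $n-1$, and $\La$
is the lattice spanned by the vectors $e_i-e_j$. We set $X_n=X(V)$ and
$Y_n=Y(V)$.

Let the generator $x_i$ act on $A$ as the homothety with centre $e_i$ and ratio
$x_i$:
\[
x_i\cdot p=e_i+x_i(p-e_i).
\]
These maps are bijections, so they define an action of $F$ on $A$. It satisfies
\begin{equation}\label{ratio}
g\cdot p-g\cdot p'=g(p-p')\qquad\text{for } g\in F,\ p,p'\in A .
\end{equation}
If $g\neq 1$ then $1-g$ is invertible in $D$. By (\ref{ratio}), the element $g$
then has exactly one fixed point in $A$, namely
\begin{equation}\label{fixed}
f(g)=e_1+(1-g)^{-1}(g\cdot e_1-e_1).
\end{equation}
Clearly $f(x_i)=e_i$ and $f(wgw^{-1})=w\cdot f(g)$.

\begin{prop}\label{action}
The formula
\[
\be\Big(\sum c_ie_i\Big)=\sum\be(c_i)\,f(\be(x_i))
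\]
defines an action of $\Br_n$ on $D^n$ by semilinear maps which preserve $A$ and
$V$. Moreover:
\begin{enumerate}
\item $\be f(g)=f(\be(g))$ for all $g\neq 1$ in $F$;
\item $\delta^k\La=t^k\La$ for all $k\in\Z$;
\item $\delta^nL=t^nL$ for every lattice $L$ in $V$.
\end{enumerate}
\end{prop}

\Proof
Each $f(\be(x_i))$ lies in $A$, so the formula maps $A$ into $A$ and $V$ into
$V$. For $p\in A$ we have, using (\ref{ratio}),
\[
\be(x_i\cdot p)=f(\be(x_i))+\be(x_i)\big(\be p-f(\be(x_i))\big)
=\be(x_i)\cdot\be p .
\]
Hence $\be(g\cdot p)=\be(g)\cdot\be p$ for all $g\in F$, and (1) follows. In
particular $\be(\ga e_i)=f(\be\ga(x_i))=(\be\ga)e_i$ for any two braids $\be$
and $\ga$. Since the identity braid acts trivially, we have an action.

Next, $\delta e_n=e_1$, and for $i<n$ we have
$\delta e_i=x_1\cdot e_{i+1}=e_1+t(e_{i+1}-e_1)$. So $\delta\La=t\La$, and (2)
follows from Lemma~\ref{semilinear}.

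Finally, $\delta^ne_i=z\cdot e_i$. For $c\in D$ this gives
\[
\delta^n\big(c(e_i-e_j)\big)=zcz^{-1}\,z(e_i-e_j)=z\,c(e_i-e_j).
\]
So $\delta^n$ acts on $V$ as multiplication by $z$. As $v(z)=n$, this proves
(3).
\done

Each vector $\be e_r$ has the form $w\cdot e_j$, where
$\be(x_r)=wx_jw^{-1}$. The next lemma computes such vectors.

\begin{lemma}\label{expand}
Let $w=x_{i_1}^{s_1}\cdots x_{i_m}^{s_m}$, where $m\geq 0$ and all $s_k\neq 0$.
Put $i_{m+1}=j$, and suppose that $i_k\neq i_{k+1}$ for $1\leq k\leq m$. Write
$w_k=x_{i_1}^{s_1}\cdots x_{i_k}^{s_k}$. Then
\begin{equation}\label{formula}
w\cdot e_j=e_{i_1}+\sum_{k=1}^m w_k\,(e_{i_{k+1}}-e_{i_k}).
\end{equation}
If $w\cdot e_j\in\cO^n$, then $\phi(u)\geq 0$ for every prefix $u$ of the
reduced word $wx_jw^{-1}$.
\end{lemma}

\Proof
Put $w_0=1$. Since $x_{i_k}$ fixes $e_{i_k}$, equation (\ref{ratio}) gives
\[
w_k\cdot e_{i_{k+1}}-w_{k-1}\cdot e_{i_k}
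=w_k\cdot e_{i_{k+1}}-w_k\cdot e_{i_k}=w_k(e_{i_{k+1}}-e_{i_k}).
\]
Summing over $k$ gives (\ref{formula}).

The elements $w_0,\dots,w_m$ of $F$ are distinct. For $k\geq 1$, the
$e_{i_k}$-coordinate of (\ref{formula}) is therefore an element of $\Q[F]$ in
which $w_k$ has coefficient $-1$. If this coordinate lies in $\cO$, then
$\phi(w_k)\geq 0$ by Lemma~\ref{ring}(1). As $\phi$ is monotone along each
syllable, it is then non-negative on all prefixes of $w$. Each remaining prefix
of $wx_jw^{-1}$ represents an element $wx_jw^{-1}u$ with $u$ a prefix of $w$,
and $\phi$ takes the value $1+\phi(u)$ on it.
\done

\section{The braids which carry $\La$ into itself}\label{Sect3}

This section contains the proof of Theorem~B (Theorem~\ref{monoid} below). We
first find the lattices $a\La$ for the generators $a$ of the dual monoid. We
then use the topology of the disc to show that every lattice
$\be\La\subseteq\La$ with $\be\neq 1$ lies in one of them.

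\subsection{The band generators}

For $1\leq i<j\leq n$ define braids $a_{ij}$ by $a_{i,i+1}=\sig_i$ and
$a_{i,j+1}=\sig_j^{-1}a_{ij}\sig_j$. These are the \emph{band generators} of
Birman, Ko and Lee \cite{BKL}, with words read in the opposite direction. The
monoid $M$ which they generate is the \emph{Birman--Ko--Lee monoid}. Induction
on $j$ shows that $a_{ij}$ acts on $F$ by
\[
x_i\mapsto x_ix_jx_i^{-1},\qquad x_j\mapsto x_i,\qquad
x_k\mapsto (x_ix_j^{-1})\,x_k\,(x_ix_j^{-1})^{-1}\quad(i<k<j),
\]
and fixes the other generators. Define a linear map $\chi_{ij}:D^n\to D$ by
\[
\chi_{ij}\Big(\sum c_ke_k\Big)=c_{i+1}+\dots+c_j .
\]

\begin{lemma}\label{band}
We have $a_{ij}\La=\{u\in\La\mid\chi_{ij}(u)\in\m\}$. In particular
$[\La:a_{ij}\La]=1$.
\end{lemma}

\Proof
Write $a=a_{ij}$. Let $k$ range over the indices with $i<k<j$, and $l$ over
those with $l<i$ or $l>j$. By (\ref{formula}),
\[
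\begin{aligned}
ae_j&=e_i, &\qquad ae_i&=e_i+x_i(e_j-e_i),\\
ae_l&=e_l, &\qquad ae_k&=e_i+x_i(e_j-e_i)+x_ix_j^{-1}(e_k-e_j).
\end{aligned}
\]
Now $v(x_i)=1$ and $v(x_ix_j^{-1})=0$. So $a\La$ has the $\cO$-basis
$t(e_j-e_i)$, $e_k-e_j$, $e_l-e_i$. On the other hand $\La$ has the
$\cO$-basis $e_j-e_i$, $e_k-e_j$, $e_l-e_i$, on which $\chi_{ij}$ takes the
values $1$, $0$, $0$.
\done

\subsection{Loops and walls}

\begin{lemma}\label{integral}
If $\be\La\subseteq\La$, then for each $r$ every prefix $u$ of the reduced word
for $\be(x_r)$ satisfies $\phi(u)\geq 0$.
\end{lemma}

\Proof
Each $x_i$ maps the set $e_1+\La=A\cap\cO^n$ into itself, so
$z\cdot e_1\in e_1+\La$. Since $1-z$ is a unit of $\cO$, equation
(\ref{fixed}) shows that $f(z)\in e_1+\La$. The braid $\be$ fixes $z$, and so
fixes $f(z)$. Therefore
\[
\be e_r-f(z)=\be(e_r-f(z))\in\be\La\subseteq\La .
\]
Thus $\be e_r\in\cO^n$, and Lemma~\ref{expand} applies.
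\done

\begin{prop}\label{key}
If $\be\neq 1$ and $\be\La\subseteq\La$, then $\be\La\subseteq a_{ij}\La$ for
some $i<j$.
\end{prop}

\Proof
Regard $F$ as the fundamental group of a disc with $n$ punctures, based at a
boundary point $*$. Choose disjoint arcs $W_1,\dots,W_n$, the \emph{walls},
joining the punctures to boundary points other than $*$. They are numbered and
co-oriented so that the word of a loop is read from its crossings with the
walls, and the boundary loop reads $z$. Cutting along the walls produces a disc
$P$. Its boundary contains, in cyclic order,
\[
*,\quad W_1^-,\ W_1^+,\quad W_2^-,\ W_2^+,\quad\dots,\quad W_n^-,\ W_n^+ .
\]
A loop reading the letter $x_k$ leaves $P$ through the side $W_k^-$ and returns
through $W_k^+$. For the letter $x_k^{-1}$ it does the opposite.

The generators $x_r$ are represented by simple loops which are disjoint except
at $*$. Since $\be$ is induced by a homeomorphism, the elements $\be(x_r)$ are
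represented by loops $\ga_1,\dots,\ga_n$ with the same property. Isotope this
system of loops to cross the walls transversely and as few times as possible.
The walls cut the loops into \emph{segments}, which are arcs in $P$, disjoint
except at $*$. No segment has both ends on the same side, since an innermost
such segment could be pushed across its wall. So each $\ga_r$ reads the reduced
word for $\be(x_r)$.

The segments of $\ga_r$ correspond to the prefixes $u$ of this word. Call
$\phi(u)$ the \emph{level} of the segment. The first segment of $\ga_r$ has
level $0$ and the last has level $1$. By Lemma~\ref{integral} no level is
negative. Hence a segment of level $0$ cannot follow a positive letter or
precede a negative one. This means that
\begin{quote}
each end of a segment of level $0$ is either $*$ or a point on a side $W_k^-$.
\end{quote}
Let $Z\subset P$ be the union of the sides $W_1^-,\dots,W_n^-$ and all the
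segments of level $0$. Partition $\{1,\dots,n\}$ into blocks, putting $k$ and
$l$ in one block when $W_k^-$ and $W_l^-$ lie in the same component of $Z$.
Distinct components are disjoint path connected subsets of a disc, so this
partition is noncrossing.

\medskip
\noindent\emph{Case I: there is only one block.}
Suppose that some $\be(x_r)$ contains a subword $x_kx_l^{-1}$. Then $k\neq l$,
and the segment between these letters joins $W_k^+$ to $W_l^+$. It does not
have level $0$, so it is disjoint from $Z$. But it separates $W_k^-$ from
$W_l^-$ in $P$, although these sides lie in one component of $Z$. So no such
subword occurs.

The first letter of $\be(x_r)$ is positive, as there are no negative levels.
Hence all its letters are positive. Since $\phi(\be(x_r))=1$, there is only one
letter. Thus $\be$ permutes the generators. It also fixes $x_1\cdots x_n$, so
$\be=1$, contrary to hypothesis.

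\medskip
\noindent\emph{Case II: there are at least two blocks.}
Among the blocks not containing $1$, choose one, $I$, for which
$\max I-\min I$ is least. It is an interval. Indeed, by the noncrossing
property, any block meeting a gap of $I$ would lie entirely in that gap,
against the choice of $I$. So $I=\{i+1,\dots,j\}$ for some $1\leq i<j\leq n$.
Write $\chi=\chi_{ij}$. Then $\chi(e_k)=\chi(e_l)$ whenever $k$ and $l$ lie in
the same block.

Fix $r$, and expand $\be e_r$ as in (\ref{formula}):
\[
\be e_r=e_{i_1}+\sum_{k=1}^m w_k(e_{i_{k+1}}-e_{i_k}).
\]
If $\phi(w_k)>0$, then $\chi$ takes a value in $\m$ on the $k$th term of the
sum. If $\phi(w_k)=0$, then the segment of $\ga_r$ corresponding to $w_k$ has
level $0$ and joins $W_{i_k}^-$ to $W_{i_{k+1}}^-$. In that case $\chi$
vanishes on the $k$th term. Therefore
\[
\chi(\be e_r)\equiv\chi(e_{i_1})\pmod{\m}.
\]
The first segment of $\ga_r$ has level $0$ and joins $*$ to $W_{i_1}^-$. So the
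block containing $i_1$ is the one determined by the component of $*$, whatever
the value of $r$. It follows that $\chi(\be e_r-\be e_s)\in\m$ for all $r$ and
$s$. These vectors span $\be\La$ over $\cO$, and so
$\be\La\subseteq a_{ij}\La$ by Lemma~\ref{band}.
\done

\subsection{The dual braid complex}

Write $\be\preceq\ga$ if $\be^{-1}\ga\in M$. The \emph{dual braid complex} has
vertex set $\Br_n$, and its simplices are the chains
\[
\be_0\prec\be_1\prec\dots\prec\be_k\preceq\be_0\delta .
\]
In the metric of \cite{BMcC} each simplex is Euclidean, and for $i<j$ the
squared length of the edge from $\be_i$ to $\be_j$ is the exponent sum of
$\be_i^{-1}\be_j$.

\begin{thm}\label{monoid}
A braid $\be$ satisfies $\be\La\subseteq\La$ if and only if $\be\in M$. In that
case $\be$ is a product of exactly $[\La:\be\La]$ band generators. The map
$\be\mapsto\be\La$ is an isomorphism from the dual braid complex onto a full
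subcomplex of $X_n$, and is an isometry on each simplex.
\end{thm}

\Proof
By Lemmas~\ref{semilinear} and~\ref{band}, a product $\be$ of $\ell$ band
generators satisfies $\be\La\subseteq\La$ and $[\La:\be\La]=\ell$.

Conversely, let $\be\La\subseteq\La$, and use induction on
$\ell=[\La:\be\La]$. If $\ell=0$, then $\be\La$ is contained in no
$a_{ij}\La$, and Proposition~\ref{key} shows that $\be=1$. If $\ell>0$, the
proposition gives a band generator $a$ with $\be\La\subseteq a\La$. Then
$a^{-1}\be\La\subseteq\La$ and $[\La:a^{-1}\be\La]=\ell-1$, so $a^{-1}\be$ is a
product of $\ell-1$ band generators.

We have shown that the stabilizer of $\La$ is trivial, that $\be\preceq\ga$ if
and only if $\be\La\supseteq\ga\La$, and that $[\be\La:\ga\La]$ is then the
exponent sum of $\be^{-1}\ga$. Also $\be\delta\La=t\,\be\La$ by
Proposition~\ref{action}(2). The last assertion follows on comparing the
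definitions of the two complexes.
\done

\section{Artin groups with no dimension gap}\label{Sect4}

We now deduce Theorem~A, together with its analogue for the quotient of
$\Br_n$ by its centre. Write $|\be|$ for word length with respect to the band
generators.

\begin{thm}\label{main}
Let $n\geq 3$.
\begin{enumerate}
\item The group $\Br_n$ acts freely by semi-simple isometries on $X_n$, and for
every braid $\be$,
\[
d_X(\La,\be\La)\ \leq\ |\be|\ \leq\ 3(n-1)\,d_X(\La,\be\La).
\]
The CAT(0) dimension of $\Br_n$ is $n-1$.
\item The group $\Br_n/\langle\delta^n\rangle$ acts by semi-simple isometries
on the Euclidean building $Y_n$, and the orbit maps are quasi-isometric
embeddings. The CAT(0) dimension of this group is $n-2$.
\end{enumerate}
In each case, all subgroups of finite index have the same CAT(0) dimension as
the whole group.
\end{thm}

\Proof
Both actions are by semi-simple isometries, by Lemma~\ref{semilinear}. The
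element $\delta^n$ acts trivially on $Y_n$, by Proposition~\ref{action}(3).

Each band generator moves $\La$ a distance $1$, which gives the first
inequality in (1). For the second, let $m_1,\dots,m_{n-1}$ be the exponents of
$\be\La$ relative to $\La$, and put $m=\max|m_i|$. Then
\[
\be\delta^m\La=t^m\be\La\subseteq\La,\qquad
[\La:\be\delta^m\La]=\sum_i(m+m_i)\leq 2m(n-1).
\]
By Theorem~\ref{monoid} we have $|\be\delta^m|\leq 2m(n-1)$. Since
$|\delta|\leq n-1$, we obtain
\begin{equation}\label{length}
|\be|\leq 3(n-1)\max_i|m_i| .
\end{equation}
Proposition~\ref{building}(2) now gives the second inequality. In particular
the action is metrically proper, and hence properly discontinuous. It is free
because $\Br_n$ is torsion free.

For (2), let $r=d_Y([\La],[\be\La])$. Each $m_i$ is within $r$ of the mean
$\overline m$. Choose $k\in\Z$ with $|\overline m+nk|\leq n$. The lattice
$\be\delta^{nk}\La=t^{nk}\be\La$ has exponents $m_i+nk$, which are at most
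$r+n$ in absolute value. By (\ref{length}),
\[
|\be\delta^{nk}|\leq 3(n-1)(r+n).
\]
An orbit map of a finitely generated group is always Lipschitz, so the orbit
maps in $Y_n$ are quasi-isometric embeddings. Again the action is properly
discontinuous.

This proves the upper bounds $n-1$ and $n-2$ for the two groups and for all
their subgroups. For the lower bounds, the full twists on the first $k$
strands, $2\leq k\leq n$, generate a free abelian subgroup of rank $n-1$ in
$\Br_n$. Its image in $\Br_n/\langle\delta^n\rangle$ has rank $n-2$. A subgroup
of finite index in either group contains a free abelian group of the same rank.
By the Flat Torus Theorem \cite[II.7.1]{BH}, any CAT(0) space on which that
subgroup acts properly discontinuously by semi-simple isometries contains a
flat of dimension $n-1$ or $n-2$ respectively.
\done

\begin{corollary}\label{others}
\begin{enumerate}
\item For $n\geq 2$, the Artin groups of types $A_n$, $B_n$, $\wtil A_n$ and
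$\wtil C_n$ have CAT(0) dimension and geometric dimension both equal to $n$.
\item For $n\geq 4$, the mapping class group of the sphere with $n$ punctures
has a subgroup of index $n$ with CAT(0) dimension $n-3$.
\item The mapping class group of the closed surface of genus two has a subgroup
of index $6$ with CAT(0) dimension $3$.
\end{enumerate}
\end{corollary}

\Proof
The Artin group of type $A_n$ is $\Br_{n+1}$, and that of type $B_n$ is a
subgroup of finite index in it. The Artin groups of types $\wtil A_n$ and
$\wtil C_n$ are subgroups of finite index in the quotient of $\Br_{n+2}$ by its
centre; see \cite{CC}. Theorem~\ref{main} gives their CAT(0) dimensions. All
these groups are torsion free, so they act freely on the contractible
$n$-dimensional complexes $X_{n+1}$ or $Y_{n+2}$. They also contain $\Z^n$.
Hence their geometric dimension is $n$.

In the mapping class group of the sphere with $n$ punctures, the stabilizer of
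one puncture has index $n$ and is the quotient of $\Br_{n-1}$ by its centre
\cite[Chapter~9]{FM}. This proves (2).

By the Birman--Hilden theorem \cite[Chapter~9]{FM}, the mapping class group of
genus two maps onto that of the sphere with six punctures, with kernel of order
two. The preimage of the stabilizer of a puncture therefore acts properly
discontinuously by semi-simple isometries on $Y_5$, which has dimension $3$.
This preimage contains $\Z^3$, which proves (3).
\done

\section{Consequences, limitations and open problems}\label{Sect5}

G.~Bell and K.~Fujiwara \cite{BF} showed that $\Br_n$ has asymptotic dimension
$n-1$. Theorem~\ref{main} gives the linearly controlled form of this result. A
Euclidean building of dimension $d$ has Assouad--Nagata dimension $d$
\cite{LS}, and $\Br_n$ contains an undistorted $\Z^{n-1}$. So the asymptotic
Assouad--Nagata dimension of $\Br_n$ is also $n-1$.

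If the dual braid complex were convex in $X_n$, then Theorem~B would show that
$\Br_n$ is a CAT(0) group. It is not convex when $n\geq 4$. To see this, note
that
\[
a_{ij}^{-1}\La=\La+\cO t^{-1}(e_i-e_j).
\]
By Theorem~\ref{monoid}, these are the only lattices $L$ in the orbit of $\La$
with $L\supseteq\La$ and $[L:\La]=1$. Since $a_{12}$ commutes with $a_{34}$ and
$a_{23}$ with $a_{14}$, the lattices
\[
L=a_{12}^{-1}\La+a_{34}^{-1}\La=(a_{12}a_{34})^{-1}\La,\qquad
L'=a_{23}^{-1}\La+a_{14}^{-1}\La=(a_{23}a_{14})^{-1}\La
\]
belong to the orbit. The geodesic from $L$ to $L'$ passes through the midpoint
of the edge joining $L+L'$ to $L\cap L'$. But
\[
L\cap L'=\La+\cO t^{-1}(e_1-e_2+e_3-e_4)
\]
is not in the orbit. So a proof of the Brady--McCammond conjecture will need
more than the embedding given here. The following problem lies between
Theorem~A and that conjecture.

\begin{question}
Does $\Br_n$ act properly discontinuously by semi-simple isometries on a
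locally finite CAT(0) complex of dimension $n-1$?
\end{question}

Our construction uses the action of $\Br_n$ on a free group, and
Proposition~\ref{key} uses the fact that this action comes from a planar
surface. We do not know what should replace these for the remaining Artin
groups of finite type.

\begin{question}
Is the CAT(0) dimension of every Artin group of finite type equal to its rank?
\end{question}

Finally, the theorem of \cite{OAI} concerns cocompact actions. It leaves room
for a positive statement about all Artin groups in terms of CAT(0) dimension.

\begin{question}
Does every finitely generated Artin group have finite CAT(0) dimension?
\end{question}

\end{document}
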